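\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumption}{Assumption A}
\numberwithin{equation}{section}
\newcommand{\po}{\partial\Omega}
\newcommand{\oo}{\overline{\Omega}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{\Large\bf Elliptic Measures on Rough Domains:\\
Characterization, Good Operators, and Robin Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a bounded one-sided non-tangentially accessible domain. We determine all probability measures on $\po$ that are the elliptic measure, with a given pole, of some uniformly elliptic operator $-\dv(A\nabla\cdot)$. They are those whose truncated Wolff potential satisfies a Harnack inequality outside a polar set. Under the capacity density condition, they are exactly the doubling measures that decay with an exponent larger than $n-2$. Each of them is the elliptic measure of an operator $-\dv(a\nabla\cdot)$ with a smooth scalar coefficient. In particular, if $\po$ is Ahlfors regular, then, whatever its dimension and whether or not it is rectifiable, there is such an operator whose elliptic measure equals the normalized surface measure and whose Dirichlet problem is solvable in $L^p$ for all $p>1$. Scalar operators of this kind had been constructed for particular Cantor sets and snowflakes. As an application, we characterize the Robin coefficients for which, with a suitable operator, the Robin harmonic measure is comparable to the surface measure at all scales, uniformly up to the Dirichlet limit.
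\end{abstract}

\section{Introduction and main results}

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a bounded one-sided non-tangentially accessible (NTA) domain; see Assumption A below. We call a real measurable matrix $A$ on $\Omega$, symmetric or not, \emph{elliptic} if, for some $\lambda_0>0$,
\[
A(x)\zeta\cdot\zeta\ge\lambda_0|\zeta|^2\quad\text{and}\quad |A(x)|\le\lambda_0^{-1}
\qquad(x\in\Omega,\ \zeta\in\mathbb R^n).
\]
Its \emph{elliptic measure} $\omega_A^x$ is the probability measure on $\po$ for which $x\mapsto\int f\,d\omega^x_A$ is the Perron solution of $\dv(A\nabla u)=0$ with Dirichlet data $f\in C(\po)$. When $\po$ carries an Ahlfors regular measure $\sigma$, the Robin problem
\begin{equation}\label{RP}\tag{RP}
\begin{cases}
-\dv(A\nabla u)=0&\text{in }\Omega,\\
A\nabla u\cdot\boldsymbol\nu+\beta u=f&\text{on }\po
\end{cases}
\end{equation}
defines in the same way the \emph{Robin harmonic measure} $\omega^x_{A,\beta}$.

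David et al.\ \cite{DDEMM} for constant $\beta$, and Wang, Yang, and Yang \cite{WYY} for variable $\beta$, proved that $\omega^x_{A,\beta}$ is proportional to $\sigma$, up to a bounded factor, on balls where $\beta$ is suitably small; see also \cite{MP}. On larger balls it is governed by $\omega_A^x$ \cite{DDEFMM}. To know what can happen there, one has to answer a basic question about the Dirichlet problem:
\begin{center}
\emph{Which measures on $\po$ are elliptic measures? Is $\sigma$ always one of them?}
\end{center}
In this article we answer both questions and apply the answers to \eqref{RP}.

The classical necessary condition is the doubling property \cite{CFMS}. In the unit disc it is also sufficient, by the quasiconformal extension theorem of Beurling and Ahlfors \cite{BA}. This is how Caffarelli, Fabes, and Kenig \cite{CFK} produced singular elliptic measures. The method is planar, because quasiconformal changes of variables do not preserve uniform ellipticity when $n\ge3$.

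For the Laplacian, the relation between harmonic measure and $\sigma$ is dictated by geometry. In codimension one, absolute continuity forces rectifiability \cite{AHM}. On Ahlfors regular boundaries of dimension larger than $n-1$ the two measures are mutually singular \cite{Az}, and in every domain harmonic measure has dimension less than $n-1+e^{-2}$ \cite{BJ}. Some specially designed sets of smaller dimension escape the dimension drop \cite{DJJ,CJT}. David and Mayboroda \cite{DM} discovered that a variable coefficient can remove the geometric obstruction. They found a \emph{good operator} outside the four-corner Cantor set, that is, an operator $-\dv(a\nabla\cdot)$ with scalar $a\sim1$ whose elliptic measure is comparable to $\sigma$. Perstneva \cite{P} did the same for certain Koch-type snowflakes. Both constructions are planar and use the explicit structure of the set.

We now fix the terminology needed for our results. Put $\delta(x):=\dist(x,\po)$.

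\begin{assumption}
$\Omega\subset\mathbb R^n$ is a bounded domain, $n\ge2$, and there is $\kappa\ge1$ with the following property. Any $x,y\in\Omega$ are joined in $\Omega$ by a curve of length at most $\kappa|x-y|$, every point $z$ of which divides it into two arcs, the shorter of length at most $\kappa\delta(z)$.
\end{assumption}

This is equivalent to the interior corkscrew and Harnack chain conditions that define one-sided NTA domains in \cite{DDEMM,WYY}; see \cite{AHMNT}.

\begin{definition}
A \emph{conductivity} is a measurable function $a$ on $\Omega$ that is bounded above and below by positive constants. It is \emph{regular} if $a\in C^\infty(\Omega)$ and $\delta^k|\nabla^ka|$ is bounded for each $k\in\mathbb N$. The \emph{truncated Wolff potential} of a measure $\mu$ on $\po$ is
\[
W_\mu(\xi,r):=\int_0^r\frac{\mu(B(\xi,t))}{t^{n-2}}\,\frac{dt}t.
\]
\end{definition}

Our first main result makes no assumption on the size of $\po$, which may have irregular points.

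\begin{theorem}\label{main}
Let $\Omega$ satisfy Assumption A, let $x_0\in\Omega$, and let $\mu$ be a Borel probability measure on $\po$. The following statements are equivalent.
\begin{itemize}
\item[\rm(i)] $\mu=\omega_A^{x_0}$ for some elliptic matrix $A$.
\item[\rm(ii)] There are a constant $C_0$ and a set $E\subset\po$, with $\po\setminus E$ polar, such that
\begin{equation}\label{W}
W_\mu(\xi,2r)\le C_0W_\mu(\eta,r)<\infty
\quad\text{whenever }\xi\in\po,\ \eta\in E,\ r>0,\ |\xi-\eta|\le r.
\end{equation}
\item[\rm(iii)] For every elliptic matrix $A$ there is a conductivity $a$ such that $\mu=\omega_{aA}^{x_0}$.
\item[\rm(iv)] There is a regular conductivity $a$ such that $\mu=\omega_{aI}^{x_0}$.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Condition \eqref{W} is preserved by convex combinations and does not involve $x_0$. Hence the elliptic measures of $\Omega$ form a convex set that is the same for all poles.
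\item[(ii)] The main implications are from (ii) to (iii) and (iv). The measure $\mu$ predicts the size $g$ of the Green function that we are looking for. We solve the \emph{linear} degenerate Neumann problem $\dv(g^2\nabla w)=0$ with boundary flux $\mu$ and prove that $w\sim1/g$. Then
\[
a:=g^2w^2\sim1\quad\text{and}\quad u:=1/w\sim g\quad\text{satisfy}\quad a\nabla u=-g^2\nabla w.
\]
So $u$ solves a uniformly elliptic equation, vanishes on the boundary, and has flux $\mu$.
\item[(iii)] Passing from a Green function $G$ to the weight $G^2$ is Doob's transform, whose doubling and Poincar\'e properties were exploited by Gyrya and Saloff-Coste \cite{GS}. Here we run it backwards. The closest earlier idea that we know is the ``magic'' exponent of David, Engelstein, and Mayboroda \cite{DEM}: for an Ahlfors regular set of dimension less than $n-2$, a negative power of its Newtonian potential solves a degenerate equation. Our kernel estimates follow the method of \cite{LSW}. For random walks with a prescribed self-similar hitting distribution, see \cite{KLW}.
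\end{itemize}
\end{remark}

The criterion is simpler under the \emph{capacity density condition}
\[
\operatorname{cap}\big(\overline{B(\xi,r)}\setminus\Omega,\,B(\xi,2r)\big)\ge cr^{n-2}
\qquad(\xi\in\po,\ 0<r\le\diam\Omega).
\]

\begin{theorem}\label{cdc}
Let $\Omega$ satisfy Assumption A and the capacity density condition. Then the statements of Theorem \ref{main} hold if and only if there are $C,\ve>0$ such that, for all $\xi\in\po$ and $0<r\le R\le\diam\Omega$,
\begin{equation}\label{M}
\mu(B(\xi,2r))\le C\mu(B(\xi,r))
\quad\text{and}\quad
\mu(B(\xi,r))\le C\Big(\frac rR\Big)^{n-2+\ve}\mu(B(\xi,R)).
\end{equation}
\end{theorem}

\begin{remark}
The necessity of \eqref{M} is essentially classical. To our knowledge, its sufficiency is new even for the unit ball of $\mathbb R^3$. Condition \eqref{M} is the definition of a \emph{pair of mixed dimension} in \cite{DDEMM,DDEFMM}. Thus, on these domains, the boundary measures admitted in that Robin theory are precisely the positive multiples of elliptic measures.
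\end{remark}

A measure $\sigma$ on $\po$ is \emph{$s$-Ahlfors regular} if $\sigma(B(\xi,r))\sim r^s$ for $\xi\in\po$ and $0<r\le\diam\Omega$. Under Assumption A this forces $s\in[n-1,n)$, and it implies the capacity density condition. We write $\gamma:=s+2-n$. The next theorem shows that a good operator always exists.

\begin{theorem}\label{good}
Let $\Omega$ satisfy Assumption A, let $x_0\in\Omega$, and let $\sigma$ be $s$-Ahlfors regular. Then there is a regular conductivity $a$ such that $\omega_{aI}^{x_0}=\sigma/\sigma(\po)$. Its Green function with pole $x_0$ is comparable to $\delta^\gamma$ near $\po$, and
\begin{equation}\label{poisson}
\frac{d\omega^x_{aI}}{d\sigma}(\xi)\sim\frac{\delta(x)^\gamma}{|x-\xi|^{s+\gamma}}
\qquad\text{for all }x\in\Omega\text{ and $\sigma$-almost all }\xi\in\po.
\end{equation}
Consequently, for every $p\in(1,\infty]$, the non-tangential maximal function of $x\mapsto\int f\,d\omega^x_{aI}$ has $L^p(\sigma)$ norm at most $C_p\|f\|_{L^p(\sigma)}$.
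\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] In contrast with \cite{DM,P}, Theorem \ref{good} holds in every dimension and needs no self-similarity. Boundaries with pieces of different dimensions are covered by Theorem \ref{cdc}.
\item[(ii)] The bound $\delta|\nabla a|\le C$ cannot be strengthened to the Dahlberg--Kenig--Pipher Carleson condition. For $n\ge3$ and $s=n-1$, that would force $\po$ to be uniformly rectifiable \cite{HMMTZ}.
\item[(iii)] We do not determine the smallest possible ratio $\sup a/\inf a$.
\end{itemize}
\end{remark}

Finally, we return to the Robin problem. Multiplying $\beta$ by $t\in(0,\infty)$ moves it from the Neumann limit to the Dirichlet limit.

\begin{theorem}\label{robin}
Let $\Omega$, $x_0$, and $\sigma$ be as in Theorem \ref{good}. Let $0\le\beta\in L^q(\sigma)$ with $q>s/\gamma$ and $\int\beta\,d\sigma=1$. The following statements are equivalent.
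\begin{itemize}
\item[\rm(i)] For some elliptic matrix $A$, uniformly in $t>0$ and in Borel sets $F\subset\po$,
\[
\frac{\omega^{x_0}_{A,t\beta}(F)}{\omega^{x_0}_{A,t\beta}(\po)}\sim\frac{\sigma(F)}{\sigma(\po)}.
\]
\item[\rm(ii)] The measure $\beta\,d\sigma$ satisfies \eqref{M}.
\item[\rm(iii)] There is a regular conductivity $a$ such that $\omega^{x_0}_{aI,t\beta}=\sigma/t$ for all $t>0$.
\end{itemize}
In this case $a$ and a constant $C$ can be chosen so that, for all $t,r>0$, $\xi\in\po$, $x\in\Omega\setminus B(\xi,Cr)$, and Borel sets $F\subset B(\xi,r)\cap\po$,
\begin{equation}\label{allscales}
C^{-1}\frac{\sigma(F)}{\sigma(B(\xi,r))}\le
\frac{\omega^x_{aI,t\beta}(F)}{\omega^x_{aI,t\beta}(B(\xi,r))}
\le C\frac{\sigma(F)}{\sigma(B(\xi,r))}.
\end{equation}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Estimate \eqref{allscales} is the conclusion of \cite[Theorem 1.3]{DDEMM} and \cite[Theorem 1.11]{WYY} without their smallness hypothesis. Constant coefficients satisfy (ii). So on every such domain there is an operator for which this estimate does not deteriorate at large scales.
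\item[(ii)] The rate of deterioration for general $A$ was asked for in \cite{DDEMM}. Let $n\ge3$, let $\beta$ be constant, and let $t$ be large. By \cite[Theorem 1.1]{DDEFMM}, the normalized density of $\omega_{A,t\beta}^{x_0}$ at $\xi$ is comparable to $\omega_A^{x_0}(B(\xi,\ell))/\sigma(B(\xi,\ell))$, where $\ell=t^{-1/\gamma}$. Theorem \ref{cdc} therefore lists all possible behaviors. For example, the measures $c|\xi-\xi_0|^{-\theta\gamma}d\sigma(\xi)$ show that the density at $\xi_0$ can be of order $t^\theta$ for any $\theta\in(-\infty,1)$, while \eqref{M} excludes $\theta\ge1$.
\end{itemize}
\end{remark}

Section \ref{S2} collects facts about Green functions and weighted Neumann problems. Theorem \ref{main} is proved in Section \ref{S3}, Theorems \ref{cdc} and \ref{good} in Section \ref{S4}, and Theorem \ref{robin} in Section \ref{S5}.

As for notation, $C$ and $c$ are positive constants that may change at each occurrence. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. Constants may depend on the fixed data $\Omega$, $x_0$, $\lambda_0$, $\mu$, $\sigma$, and $\beta$, but not on variable points, radii, or $t$. If $B=B(z,r)$, then $kB:=B(z,kr)$. Lebesgue measure is denoted by $|\cdot|$.

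\section{Preliminaries}\label{S2}

From now on Assumption A holds and, after a dilation, $\diam\Omega=1$. For each $z\in\oo$ and $r\in(0,4]$, Assumption A provides a \emph{corkscrew point} $z_r$ with
\[
B(z_r,2c_1r)\subset\Omega\cap B(z,r),\qquad c_1=c_1(\kappa)>0.
\]

We use the following standard potential theory; see \cite{HKM,LSW}. A bounded solution in a bounded domain is non-negative if its lower limit is non-negative at all boundary points outside a polar set. For $x\in\Omega$, the Green function $G^x=G_A^x$ is a positive solution of $\dv(A^T\nabla G^x)=0$ in $\Omega\setminus\{x\}$. After multiplication by a smooth cutoff vanishing near $x$, it is bounded and belongs to $W^{1,2}_0(\Omega)$. It tends to zero at every regular boundary point, and the irregular points form a polar set. Moreover,
\begin{equation}\label{riesz}
\int_\Omega A^T\nabla G^x\cdot\nabla\varphi\,dy=-\int_{\po}\varphi\,d\omega_A^x
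\end{equation}
for every Lipschitz function $\varphi$ that vanishes near $x$.

\begin{definition}
A continuous function $g:\Omega\to(0,\infty)$ is \emph{tame} if, for every $M\ge1$, there is $C_M\ge1$ such that
\begin{equation}\label{tame}
g(y)\le C_Mg(x)\quad\text{whenever }x,y\in\Omega\text{ and }|x-y|\le M\delta(x).
\end{equation}
Given $g$, put $dm:=g^2\mathbf 1_\Omega\,dx$, $V(z,r):=m(B(z,r))$, and $f_B:=m(B)^{-1}\int_Bf\,dm$. Let $H$ be the closure of the Lipschitz functions on $\oo$ in the norm $[\int(f^2+|\nabla f|^2)\,dm]^{1/2}$.
\end{definition}

In the next two lemmas, the constants depend on $g$ only through the numbers $C_M$.

\begin{lemma}\label{PI}
Let $g$ be tame. There is $\Lambda\ge1$ such that the following holds for $B=B(z,r)$ with $z\in\oo$ and $r\in(0,4]$.
\begin{itemize}
\item[\rm(i)] $V(z,2r)\sim V(z,r)\sim r^ng(z_r)^2$, and $m(S)\lesssim|S|r^{-n}V(z,r)$ for measurable $S\subset B$.
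\item[\rm(ii)] For $p\in\{1,2\}$ and $f\in W^{1,1}_{\rm loc}(\Omega)\cap L^1(m)$,
\[
\int_B|f-f_B|^p\,dm\lesssim r^p\int_{\Lambda B}|\nabla f|^p\,dm.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{tame}, $g\lesssim g(z_r)$ on $\Omega\cap2B$ and $g\gtrsim g(z_r)$ on $B':=B(z_r,c_1r)$. This gives (i).

Let $b$ be the Lebesgue mean of $f$ on $B'$. We claim that, if $\Lambda$ is large, then for almost every $x\in\Omega\cap B$,
\begin{equation}\label{carrot}
|f(x)-b|\lesssim\int_{T_x}\frac{|\nabla f(y)|}{|x-y|^{n-1}}\,dy,
\qquad T_x:=\{y\in\Omega\cap\Lambda B:\ |x-y|\le\Lambda\delta(y)\}.
\end{equation}
For $x\in B'$ this is the usual estimate on a ball. Otherwise, let $y(\tau)$, $0\le\tau\le L$, be the curve of Assumption A from $x$ to $z_r$, parametrized by arc length. Then $L\sim r$ and $\delta(y(\tau))\gtrsim\tau$. Put $\tau_j:=(1-c/2)^jL$ with $c$ small. The balls $B(y(\tau_j),c\tau_j)$ lie in $T_x$ and shrink to $x$. Consecutive ones overlap in a fixed proportion, and the first lies in $B'$. Summing the $L^1$ Poincar\'e inequalities on these balls gives \eqref{carrot} at Lebesgue points of $f$.

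For $y\in T_x$ we have $g(x)\lesssim g(y)$. Hence $g^{2/p}|f-b|$ is dominated on $\Omega\cap B$ by the convolution of $g^{2/p}|\nabla f|\mathbf 1_{\Omega\cap\Lambda B}$ with $|\cdot|^{1-n}\mathbf 1_{B(0,2\Lambda r)}$. Young's inequality gives (ii).
\end{proof}

\begin{lemma}\label{harnack}
Let $g$ be tame and let $A$ be elliptic. After enlarging $\Lambda$, the following holds for $B=B(z,r)$ with $z\in\oo$ and $r\le\Lambda^{-1}$. Suppose that $f\ge0$ and that $\chi f\in H$ for every Lipschitz function $\chi$ compactly supported in $\Lambda B$.
\begin{itemize}
\item[\rm(i)] If $\int A\nabla f\cdot\nabla\chi\,dm\le0$ for all such $\chi\ge0$, then $f$ is bounded on $\Omega\cap B$.
\item[\rm(ii)] If $\int A\nabla f\cdot\nabla\chi\,dm=0$ for all such $\chi$, then $f$ has a continuous representative on $\oo\cap B$, and $\sup_{\oo\cap B}f\lesssim\inf_{\oo\cap B}f$.
\end{itemize}
\end{lemma}

\begin{proof}
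By Lemma \ref{PI}, $(\oo,m)$ is a complete doubling metric measure space with a weak $(1,1)$-Poincar\'e inequality. By density we may test with $\chi^2(f-k)^+$, and we get
\[
\int\chi^2|\nabla(f-k)^+|^2\,dm\lesssim\int|\nabla\chi|^2[(f-k)^+]^2\,dm\qquad(k\in\mathbb R).
\]
Thus $f$ belongs to the De Giorgi class, and in case (ii) so does $-f$. On such a space, a function in the De Giorgi class is locally bounded above. If its negative is also in the class, it is locally H\"older continuous and, when non-negative, satisfies the Harnack inequality \cite[Sections 4, 5, and 7]{KS}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S3}

We begin with kernel estimates for a degenerate Neumann problem with a sink at $x_0$. Fix an elliptic matrix $A$ and a smooth tame function $g$. Put $\rho:=\delta(x_0)/4$ and $B_0:=B(x_0,\rho)$. For $t\in(0,1]$, let $\Gamma(t):=t^{2-n}$ if $n\ge3$ and $\Gamma(t):=\log(e/t)$ if $n=2$. Choose a positive function $h\in C^\infty(\Omega\setminus\{x_0\})$ with
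\[
h(x)=\Gamma(|x-x_0|)\ \text{ in }B_0,\qquad h=g\ \text{ in }\Omega\setminus2B_0.
\]
Then $g\lesssim h$ everywhere and $g\sim h$ outside $\frac12B_0$. Let $H_0$ be the completion of the Lipschitz functions on $\oo$ that vanish near $x_0$, in the norm $\|f\|:=\|h\nabla f\|_{L^2(\Omega)}$. Define
\[
\mathcal E(f,\varphi):=\int_\Omega h^2A^T\nabla f\cdot\nabla\varphi\,dx,
\qquad
\Phi(\xi,r):=\int_r^4\frac{t\,dt}{V(\xi,t)}\quad(\xi\in\po,\ 0<r\le2).
\]
Lemma \ref{PI}(i) gives $V(\xi,t)\gtrsim(t/r)^nV(\xi,r)$ for $r\le t\le4$. Therefore
\begin{equation}\label{Phi}
1\lesssim\Phi(\xi,r)\sim\Phi(\xi,r/2),\qquad
\frac{r^2}{V(\xi,r)}\lesssim\Phi(\xi,r)\lesssim\frac{r^2\log(4/r)}{V(\xi,r)}.
\end{equation}
Splitting $\Omega$ into dyadic annuli about $\xi$, we also get
\begin{equation}\label{kr}
\int K_r^2\,dm\lesssim\Phi(\xi,r),\qquad\text{where }
K_r(x):=\frac{R}{V(\xi,R)},\quad R:=\max\{r,|x-\xi|\}.
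\end{equation}

\begin{lemma}\label{means}
The space $H_0$ embeds continuously in $H$. For $f\in H_0$,
\begin{align}
r^{1-n}\int_{\partial B(x_0,r)}f^2\,dS&\lesssim\frac{\|f\|^2}{\Gamma(r)}&&(0<r\le\rho),\label{mean0}\\
|f_{B(\xi,r)}|^2&\lesssim\Phi(\xi,r)\|f\|^2&&(\xi\in\po,\ 0<r\le2).\label{mean1}
\end{align}
\end{lemma}

\begin{proof}
It suffices to consider Lipschitz functions $f$ that vanish near $x_0$. Since $t^{n-1}|\Gamma'(t)|$ is constant, $\int_0^r\Gamma(t)^{-2}t^{1-n}\,dt=c/\Gamma(r)$. Integration along rays and the Cauchy--Schwarz inequality give \eqref{mean0}. In particular $\int_{B_0}f^2\,dm\lesssim\|f\|^2$. Lemma \ref{PI}(ii) on a ball containing $\Omega$ then gives $\int f^2\,dm\lesssim\|f\|^2$, which is the embedding.

Next, apply Lemma \ref{PI}(ii) with $p=1$ to the balls $B(\xi,2^jr)$. The numbers $2^jr/V(\xi,2^jr)$ decay geometrically, so
\[
|f_{B(\xi,r)}-f_\Omega|\lesssim\sum_{j\ge0,\ 2^jr\le4}\frac{2^jr}{V(\xi,2^jr)}\int_{B(\xi,\Lambda2^jr)}|\nabla f|\,dm
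\lesssim\int K_r|\nabla f|\,dm.
\]
Now \eqref{mean1} follows from \eqref{kr}, $|f_\Omega|\lesssim\|f\|$, and $\Phi\gtrsim1$.
\end{proof}

Note that $H_0$ is stable under $f\mapsto\min\{f,k\}$ for $k\ge0$, and under multiplication by Lipschitz functions that are constant near $x_0$.

\begin{proposition}\label{kernel}
There is $C_1\ge2$ with the following property. For $\xi\in\po$ and $0<\ve<\rho/C_1$, there is a non-negative function $N=N_{\xi,\ve}\in H_0$ such that
\begin{equation}\label{eqN}
\mathcal E(N,\varphi)=\varphi_{B(\xi,\ve)}\qquad(\varphi\in H_0).
\end{equation}
Uniformly in $\xi$ and $\ve$, it satisfies
\begin{itemize}
\item[\rm(i)] $N(x)\sim\Phi(\xi,|x-\xi|)$ for $x\in\Omega\setminus B_0$ with $|x-\xi|\ge C_1\ve$;
\item[\rm(ii)] $N\sim1/h$ in $B_0\setminus\{x_0\}$;
\item[\rm(iii)] $\int_Sh^2|\nabla N|\,dx\lesssim|S|^{1/(2n)}$ for measurable $S\subset\Omega\setminus2B_0$.
\end{itemize}
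\end{proposition}

\begin{proof}
By \eqref{mean1} and the Lax--Milgram theorem, \eqref{eqN} has a unique solution. Testing with $\min\{N,0\}$ shows that $N\ge0$. Testing with $N$ and with $\min\{N,k\}$ gives
\begin{equation}\label{energy}
\|N\|^2\lesssim\Phi(\xi,\ve),\qquad\|\min\{N,k\}\|^2\lesssim k\quad(k\ge0).
\end{equation}

\emph{Step 1: Harnack inequalities.} Let $x\in\oo\setminus\{x_0\}$ and $|x-\xi|\ge2\ve$. Then $N$ is continuous near $x$ and
\begin{equation}\label{loc}
N\sim N(x)\quad\text{on }\oo\cap B\big(x,c\min\{|x-\xi|,|x-x_0|\}\big).
\end{equation}
For $x\notin B_0$ this is Lemma \ref{harnack} with the matrix $(h/g)^2A^T$. For $x\in B_0$ it is the classical Harnack inequality, since $h\sim h(x)$ on $B(x,|x-x_0|/2)$.

Let $x,x'\in\Omega\setminus B_0$ have distances to $\xi$ in $[r,Mr]$, with $M$ fixed. The curve of Assumption A between them has length $\lesssim r$. Each of its points $z$ satisfies
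\[
\kappa|z-\xi|\ge\kappa\delta(z)\ge\min\{|z-x|,|z-x'|\}\ge r-|z-\xi|,
\]
so $|z-\xi|\ge r/(1+\kappa)$. If the curve enters $B_0$, then $r\sim1$, and we replace the part between its first and last points on $\partial B_0$ by an arc of $\partial B_0$. Put $C_1:=2(1+\kappa)$. If $r\ge C_1\ve$, a bounded number of applications of \eqref{loc} gives
\begin{equation}\label{ann}
N(x)\sim N(x').
\end{equation}
By continuity this also holds for boundary points $x,x'$.

\emph{Step 2: proof of} (i). Let $x$ be as in (i), $r:=|x-\xi|$, and $k:=N(x)$. By \eqref{loc} and doubling, the mean of $\min\{N,k\}$ on $B(\xi,2r)$ is at least $ck$. So \eqref{mean1} and \eqref{energy} give $k^2\lesssim\Phi(\xi,r)k$. This is the upper bound.

For the lower bound, let $C_1\ve\le r\le\rho$, and now let $k$ be the maximum of $N$ on $\oo\cap\partial B(\xi,r)$. For $k'>k$, the function $(N-k')^+$ vanishes near this sphere. Its product with the indicator function of $\{|x-\xi|>r\}$ therefore belongs to $H_0$, and testing \eqref{eqN} with this product shows that it is zero. Thus $N\le k$ outside $B(\xi,r)$, and \eqref{energy} gives
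\[
\int_{\Omega\setminus B(\xi,r)}h^2|\nabla N|^2\,dx\lesssim k.
\]
Let $\chi$ be a fixed Lipschitz function equal to $0$ on $B_0$ and to $1$ outside $2B_0$. Put
\[
\psi(x):=\chi(x)\,\Phi(\xi,\max\{r,|x-\xi|\}).
\]
Then $\psi=\Phi(\xi,r)$ on $B(\xi,r)$, and $\|\psi\|^2\lesssim\Phi(\xi,r)$ by \eqref{Phi} and \eqref{kr}. Hence
\[
\Phi(\xi,r)=\mathcal E(N,\psi)\lesssim k^{1/2}\Phi(\xi,r)^{1/2}.
\]
With \eqref{ann}, this proves the lower bound when $|x-\xi|\le\rho$. For the remaining $x$, use \eqref{ann} with $r=\rho$ and $M=1/\rho$.

\emph{Step 3: proof of} (ii). Let $0<r<\rho$ and let $k$ be the maximum of $N$ on $\partial B(x_0,r)$. By \eqref{loc}, $N\sim k$ on this sphere. Applying \eqref{mean0} and \eqref{energy} to $\min\{N,k\}$, we get $k\lesssim1/\Gamma(r)$.

The truncation used in Step 2 shows that $N\le k$ in $B(x_0,r)$. Let
\[
\psi(x):=\min\{1/\Gamma(|x-x_0|),\,1/\Gamma(r)\}.
\]
Then $\|\psi\|^2=c/\Gamma(r)$, and $\psi\in H_0$ because it is the limit of $(\psi-\tau)^+$ as $\tau\downarrow0$. Its gradient vanishes outside $B(x_0,r)$. Thus $1/\Gamma(r)=\mathcal E(N,\psi)\lesssim k^{1/2}\Gamma(r)^{-1/2}$, and (ii) follows.

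\emph{Step 4: proof of} (iii). For $r_j:=2^jC_1\ve\le2$, put $S_0:=S\cap B(\xi,r_0)$ and $S_j:=S\cap B(\xi,r_j)\setminus B(\xi,r_{j-1})$ for $j\ge1$. By (i) and \eqref{energy}, $\int_{S_j}|\nabla N|^2\,dm\lesssim\Phi(\xi,r_j)$ for every $j\ge0$. The Cauchy--Schwarz inequality, Lemma \ref{PI}(i), and \eqref{Phi} give
\[
\int_{S_j}|\nabla N|\,dm\lesssim r_j\sqrt{\log(4/r_j)}\,\min\{1,|S|r_j^{-n}\}^{1/2}
\le\sqrt{r_j\log(4/r_j)}\;|S|^{1/(2n)}.
\]
Summing over $j$ proves (iii).
\end{proof}

The next lemma gives the necessity of \eqref{W}. It combines Wolff potential estimates with a Carleson estimate that needs no exterior condition; for the Laplacian, compare \cite{Ai}.

\begin{lemma}\label{nec}
Let $A$ be elliptic, $\omega:=\omega_A^{x_0}$, $G:=G_A^{x_0}$, and $G^*(\xi,r):=\sup_{\Omega\cap B(\xi,r)}G$. There is $r_1>0$ such that, for $0<r\le r_1$, all $\xi\in\po$, and all regular points $\eta\in\po$,
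\[
G^*(\xi,2r)\lesssim G^*(\xi,r),\qquad W_\omega(\xi,r)\lesssim G^*(\xi,r),\qquad G^*(\eta,r)\lesssim W_\omega(\eta,r).
\]
\end{lemma}

\begin{proof}
Outside $\Omega$, put $A:=I$ and $G:=0$. By \eqref{riesz}, $G$ is a subsolution in $\mathbb R^n\setminus\{x_0\}$. For small $r$, the Harnack inequality along the curves of Assumption A gives
\[
G(y)\lesssim[r/\delta(y)]^{C}G(\xi_r)\qquad(y\in\Omega\cap B(\xi,2r)).
\]
The corkscrew points make $\po$ porous, so $\int_{\Omega\cap B(\xi,2r)}(r/\delta)^{c}\,dy\lesssim r^n$ for some $c>0$. Moser's local bound for subsolutions, used with a small positive exponent, now yields $G^*(\xi,r)\lesssim G(\xi_r)$. Since $G(\xi_{2r})\sim G(\xi_r)$, the first estimate follows.

Let $B:=B(\xi,3r)$, and let $U$ solve $\dv(A^T\nabla U)=0$ in $B$ with $P:=U-G\in W_0^{1,2}(B)$. Then $G\le U\le G^*(\xi,3r)$, and $P\ge0$ satisfies $-\dv(A^T\nabla P)=\omega$ in $B$. For the lower semicontinuous representative of $P$, \cite[Theorem 1.6]{KM} states that
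\[
W_\omega(\xi,r)\lesssim P(\xi)\lesssim k+W_\omega(\xi,2r),\qquad k:=\inf_{B(\xi,r)}P.
\]
The left inequality gives the second estimate of the lemma. Testing the equation for $P$ with $\min\{P,k\}$ gives $k^2r^{n-2}\lesssim k\omega(B)$, and so $P(\xi)\lesssim W_\omega(\xi,4r)$. If $\xi=\eta$ is regular, then $P(\eta)=U(\eta)$. The Harnack inequality for $U$ then gives
\[
G^*(\eta,4r)\lesssim G^*(\eta,r)\lesssim U(\eta)\lesssim W_\omega(\eta,4r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each of (iii) and (iv) implies (i).

Assume (i), and let $E$ be the set of regular points. For small $r$, and $\xi,\eta$ as in \eqref{W}, Lemma \ref{nec} gives
\[
W_\mu(\xi,2r)\lesssim G^*(\eta,3r)\lesssim W_\mu(\eta,r)<\infty.
\]
For a fixed small $r_2$, the same lemma shows that $W_\mu(\cdot,r_2)$ is bounded above on $\po$ and bounded away from zero on $E$. For $r\ge r_2$, both sides of \eqref{W} can therefore be compared with $1+\int_{r_2}^rt^{1-n}\,dt$. This proves (ii).

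Now assume (ii), and fix an elliptic matrix $A$. We write $W:=W_\mu$ and prove (iii) and (iv) in five steps.

\emph{Step 1: the weight.} The set $E$ is not empty, because $\po$ is not polar. By \eqref{W}, $W(\cdot,2)$ is bounded on $\po$. Thus $\mu$ has finite energy and charges no polar set, so $\mu(E)=1$. For $\eta\in E$ we have $W(\eta,2r)\sim W(\eta,r)>0$ and $W(\eta,2)\sim1$.

For $x\in\Omega$, put $d(x):=\dist(x,E)\ge\delta(x)$, choose $\hat x\in E$ with $|x-\hat x|\le2d(x)$, and set
\[
g_0(x):=W(\hat x,d(x)).
\]
If $|x-y|\le M\delta(x)$, then $d(y)$ and $|\hat x-\hat y|$ are at most $(3M+4)d(x)$. Hence \eqref{W} shows that $g_0$ satisfies \eqref{tame}. In particular, $g_0$ is comparable to a constant on each Whitney cube. A Whitney partition of unity then produces a smooth tame function $g\sim g_0$ with $|\nabla^kg|\lesssim_k g\delta^{-k}$ for all $k$. By \eqref{W} and Lemma \ref{PI}(i),
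\begin{equation}\label{gW}
g(x)\lesssim W(\eta,|x-\eta|),\qquad V(\eta,t)\sim t^nW(\eta,t)^2
\qquad(x\in\Omega,\ \eta\in E,\ 0<t\le4).
\end{equation}

\emph{Step 2: the key estimate.} We claim that
\begin{equation}\label{key}
J(x):=\int\Phi(\xi,|x-\xi|)\,d\mu(\xi)\sim\frac1{g(x)}\qquad(x\in\Omega).
\end{equation}
Write $d:=d(x)$ and $F(t):=W(\hat x,t)$, so that $F'(t)=\mu(B(\hat x,t))t^{1-n}$ almost everywhere. If $\xi\in E$ and $t>|x-\xi|$, then $t>d$ and $|\xi-\hat x|\le3t$. Hence $V(\xi,t)\sim t^nF(t)^2$, and Fubini's theorem gives
\[
J(x)\sim\int_d^4\frac{\mu(B(x,t))}{F(t)^2}\,t^{1-n}\,dt.
\]
For $t\ge d$ we have $B(x,t)\subset B(\hat x,3t)$. Since $F$ is doubling,
\[
J(x)\lesssim\int_{3d}^{12}\frac{F'(t)}{F(t)^2}\,dt\le\frac1{F(3d)}.
\]
For $t\ge4d$ we have $B(x,t)\supset B(\hat x,t/2)$, and so
\[
J(x)\gtrsim\int_{2d}^{2}\frac{F'(t)}{F(t)^2}\,dt=\frac1{F(2d)}-\frac1{F(2)}.
\]
Also $J(x)\gtrsim1\sim1/F(2)$ by \eqref{Phi}. Adding the two lower bounds proves \eqref{key}.

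\emph{Step 3: the potential of $\mu$.} For large $j$, partition $\po$ into finitely many Borel sets $Q_{j,i}$ of diameter at most $1/j$, and pick $\xi_{j,i}\in Q_{j,i}$. Using Proposition \ref{kernel} for this $g$, put
\begin{equation}\label{wj}
w_j:=\sum_i\mu(Q_{j,i})\,N_{\xi_{j,i},1/j}.
\end{equation}
Let $K\subset\Omega\setminus\{x_0\}$ be compact. For large $j$, $\dv(h^2A^T\nabla w_j)=0$ near $K$. Moreover, by Proposition \ref{kernel}(i), (ii), doubling, and \eqref{key}, $w_j\sim1/h$ on $K$ with constants independent of $K$. By interior estimates, a subsequence converges locally uniformly, and weakly in $W^{1,2}_{\rm loc}(\Omega\setminus\{x_0\})$, to a function $w$ with
\begin{equation}\label{wh}
w\sim1/h\quad\text{in }\Omega\setminus\{x_0\}.
\end{equation}
By Proposition \ref{kernel}(iii), the integral of $h^2|\nabla w_j|$ over $\{x\in\Omega:\delta(x)<\tau\}$ tends to zero with $\tau$, uniformly in $j$. We may therefore pass to the limit in \eqref{eqN}. For every Lipschitz function $\varphi$ that vanishes near $x_0$, this gives
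\begin{equation}\label{flux}
\int_\Omega h^2A^T\nabla w\cdot\nabla\varphi\,dx=\int\varphi\,d\mu.
\end{equation}

\emph{Step 4: the conductivity.} Define
\[
a:=(hw)^2,\qquad u:=1/w.
\]
By \eqref{wh}, $a$ is a conductivity and $u\sim h$. Since $a\nabla u=-h^2\nabla w$, identity \eqref{flux} becomes
\begin{equation}\label{uflux}
\int_\Omega aA^T\nabla u\cdot\nabla\varphi\,dx=-\int\varphi\,d\mu.
\end{equation}
Let $\mathcal P$ be the class of non-negative solutions of $\dv(aA^T\nabla\cdot)=0$ in $\Omega\setminus\{x_0\}$ that are bounded near $\po$ and tend to zero on $\po$ outside a polar set. It contains $G:=G_{aA}^{x_0}$. It also contains $u$, because \eqref{gW} shows that $g(x)\to0$ as $x\to\eta\in E$.

Let $U\in\mathcal P$. The Harnack inequality on $\partial B(x_0,r)$ and the maximum principle give $\sup U/G\lesssim\inf U/G$ on $\Omega\setminus B(x_0,r)$, uniformly in $r\le\rho$. So $U=0$ whenever $\inf_{\Omega\setminus\{x_0\}}U/G=0$. Applying this to $U=u-cG$ with $c:=\inf u/G$, we find that $u=cG$. Comparing \eqref{uflux} with \eqref{riesz} gives $\mu=c\,\omega_{aA}^{x_0}$. Both $\mu$ and $\omega_{aA}^{x_0}$ are probability measures, so $c=1$. This proves (iii), and it also shows that
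\begin{equation}\label{Gg}
G_{aA}^{x_0}\sim g\quad\text{in }\Omega\setminus B_0.
\end{equation}

\emph{Step 5: smoothness.} Let $A=I$. Then $w$ is smooth in $\Omega\setminus\{x_0\}$. Rescaled interior estimates give $|\nabla^kw|\lesssim_k w\delta^{-k}$ outside $B_0$, and hence $|\nabla^ka|\lesssim_k\delta^{-k}$ there. In $B_0\setminus\{x_0\}$ the function $h$ is harmonic, so
\[
h\Delta(hw)=\dv(h^2\nabla w)=0.
\]
The bounded harmonic function $hw$ extends smoothly across $x_0$. Thus $a$ is regular, and (iv) is proved.
\end{proof}

\section{Proofs of Theorems \ref{cdc} and \ref{good}}\label{S4}

\begin{proof}[Proof of Theorem \ref{cdc}]
If \eqref{M} holds, then
\begin{equation}\label{Wmu}
W_\mu(\xi,r)\sim r^{2-n}\mu(B(\xi,r))\qquad(\xi\in\po,\ 0<r\le1),
\end{equation}
and \eqref{W} follows with $E=\po$.

Conversely, let $\mu=\omega_A^{x_0}$. By the capacity density condition, every boundary point is regular and $G^*(\xi,r)\lesssim(r/R)^\ve G^*(\xi,R)$ for some $\ve>0$ and all $r\le R\le r_1$; see \cite[Chapter 6]{HKM}. By Lemma \ref{nec}, $W_\mu(\xi,\cdot)$ is doubling and
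\begin{equation}\label{decay}
W_\mu(\xi,r)\lesssim(r/R)^\ve W_\mu(\xi,R)\qquad(0<r\le R\le1).
\end{equation}
Fix $\theta\in(0,1)$ such that $W_\mu(\xi,\theta r)\le\frac12W_\mu(\xi,r)$ for all $\xi$ and $r\le1$. Then
\[
W_\mu(\xi,r)\le2\int_{\theta r}^r\frac{\mu(B(\xi,t))}{t^{n-1}}\,dt
\lesssim r^{2-n}\mu(B(\xi,r))\lesssim W_\mu(\xi,2r)\lesssim W_\mu(\xi,r).
\]
So \eqref{Wmu} holds. Together with doubling and \eqref{decay}, it gives \eqref{M}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{good}]
The measure $\mu:=\sigma/\sigma(\po)$ satisfies \eqref{M}. Apply the construction of Section \ref{S3} with $A=I$ and $E=\po$. In this case
\[
g\sim\delta^\gamma,\qquad V(\xi,r)\sim r^{n+2\gamma},\qquad\Phi(\xi,r)\sim r^{-s-\gamma}.
\]
We obtain a regular conductivity $a$ with $\omega_{aI}^{x_0}=\mu$, and \eqref{Gg} is the stated Green function estimate.

To prove \eqref{poisson}, let $0\le f\in C(\po)$. Insert the factor $f(\xi_{j,i})$ in each term of \eqref{wj}. Along a further subsequence these sums converge to a function $w^f$ with $\dv(h^2\nabla w^f)=0$ in $\Omega\setminus\{x_0\}$. The quotient $U:=w^f/w$ is bounded, and
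\[
a\nabla U=h^2(w\nabla w^f-w^f\nabla w)
\]
is divergence free. Since a point is removable for bounded solutions, $\dv(a\nabla U)=0$ in $\Omega$. Let $p(x,\xi)$ denote the right-hand side of \eqref{poisson}. For $x\in\Omega\setminus B_0$ and $\eta\in\po$, Proposition \ref{kernel}(i) and \eqref{wh} give
\[
U(x)\sim\int p(x,\xi)f(\xi)\,d\sigma(\xi),\qquad
|U(x)-f(\eta)|\lesssim\int p(x,\xi)|f(\xi)-f(\eta)|\,d\sigma(\xi).
\]
The integrals $\int p(x,\cdot)\,d\sigma$ are bounded, and $p(x,\cdot)\to0$ uniformly away from $\eta$ as $x\to\eta$. Hence $U$ has boundary values $f$, and $U(x)=\int f\,d\omega^x_{aI}$. This proves \eqref{poisson} for $x\notin B_0$, and the Harnack inequality extends it to $B_0$.

Finally, suppose that $|x-\eta|\le M\delta(x)$. Summing over dyadic annuli shows that $\int p(x,\cdot)|f|\,d\sigma$ is at most $C(M)$ times the Hardy--Littlewood maximal function of $f$ at $\eta$. The $L^p$ estimate follows.
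\end{proof}

\section{Proof of Theorem \ref{robin}}\label{S5}

We first express the Robin harmonic measure in terms of $\omega_A^x$. Under the hypotheses of Theorem \ref{robin}, Lipschitz functions are dense in $W^{1,2}(\Omega)$. The trace operator $\Tr$ maps this space boundedly into $L^{2q'}(\sigma)$, where $1/q+1/q'=1$, and its kernel is $W_0^{1,2}(\Omega)$. For each $t>0$, the form
\[
B_t[u,\varphi]:=\int_\Omega A\nabla u\cdot\nabla\varphi\,dx+t\int_{\po}\beta\Tr u\,\Tr\varphi\,d\sigma
\]
is bounded and coercive on $W^{1,2}(\Omega)$. For these facts see \cite{DFM}, \cite[Section 2]{DDEMM}, and \cite[Section 2]{WYY}. The weak solution $u_f$ of \eqref{RP} with coefficient $t\beta$ is defined by $B_t[u_f,\varphi]=\int f\Tr\varphi\,d\sigma$.

For $\varphi\in W^{1,2}(\Omega)$, let $\mathcal H\varphi$ be the solution of $\dv(A\nabla\cdot)=0$ with $\mathcal H\varphi-\varphi\in W^{1,2}_0(\Omega)$. The functional $\varphi\mapsto\mathcal H\varphi(x)$ is positive and bounded, and it equals $\int\varphi\,d\omega_A^x$ on Lipschitz functions. So there is a unique $v_t^x\in W^{1,2}(\Omega)$ with
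\begin{equation}\label{v}
B_t[\varphi,v_t^x]=\mathcal H\varphi(x)\qquad(\varphi\in W^{1,2}(\Omega)).
\end{equation}
Taking $\varphi=\min\{v_t^x,0\}$ shows that $v_t^x\ge0$. Taking $\varphi=u_f$ shows that
\begin{equation}\label{dens}
d\omega^x_{A,t\beta}=\Tr v_t^x\,d\sigma.
\end{equation}

\begin{proof}[Proof of Theorem \ref{robin}]
Clearly (iii) implies (i).

Assume (i), and write $v_t:=v_t^{x_0}$. Taking $\varphi=1$ in \eqref{v} gives $t\int\beta\Tr v_t\,d\sigma=1$. By (i) and \eqref{dens}, it follows that $\Tr v_t\sim1/t$ almost everywhere. Thus $(v_t-C/t)^+\in W_0^{1,2}(\Omega)$, and the maximum principle gives
\[
\|\nabla v_t\|_{L^2(\Omega)}^2\lesssim B_t[v_t,v_t]=\mathcal Hv_t(x_0)\lesssim1/t.
\]
Letting $t\to\infty$ in \eqref{v}, we see that $t\beta\Tr v_t\,d\sigma$ converges weakly to $\omega_A^{x_0}$. Hence $\omega_A^{x_0}\sim\beta\,d\sigma$, and Theorem \ref{cdc} gives (ii).

Assume (ii). Let $a$ and $g$ be given by the construction of Section \ref{S3} for $d\mu=\beta\,d\sigma$ and the identity matrix. From now on, $A:=aI$. Since $\omega_A^{x_0}=\mu$, the constant $1/t$ solves \eqref{v} with $x=x_0$. So \eqref{dens} gives (iii).

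It remains to prove \eqref{allscales}. Put
\[
U:=G_A^x+v_t^x>0,\qquad U_0:=G_A^{x_0}+1/t,\qquad B:=B(\xi,r).
\]
The existence of $x\in\Omega\setminus CB$ forces $r\le1/C$. So, if $C$ is large, $2\Lambda B$ avoids both $x$ and $2B_0$. By \eqref{riesz}, \eqref{v}, and density,
\[
B_t[\varphi,U]=B_t[\varphi,U_0]=0
\]
for all $\varphi\in W^{1,2}(\Omega)$ with support in a compact subset of $2\Lambda B$. Since $\beta\Tr U\ge0$, Lemma \ref{harnack}(i) with the weight $1$ applies to $U$ on small balls. Hence $U$, like $U_0$, is bounded on $\Omega\cap\Lambda B$, and $U/U_0\in W^{1,2}(\Omega\cap\Lambda B)$.

Let $\chi$ be a Lipschitz function compactly supported in $\Lambda B$. The boundary terms cancel in the identity
\[
0=B_t[\chi U_0,U]-B_t[\chi U,U_0]=\int_\Omega aU_0^2\,\nabla\Big(\frac U{U_0}\Big)\cdot\nabla\chi\,dy.
\]
By \eqref{Gg}, $aU_0^2\sim(g+1/t)^2$ on $\Omega\cap\Lambda B$. The function $g+1/t$ is tame with the same constants $C_M$ as $g$, and its space $H$ is $W^{1,2}(\Omega)$. Lemma \ref{harnack}(ii) therefore gives a number $k>0$ such that $U\sim kU_0$ on $\Omega\cap B$, with constants independent of $t$, $\xi$, $r$, and $x$. Taking traces, we obtain $\Tr v_t^x\sim k/t$ almost everywhere on $B\cap\po$. In view of \eqref{dens}, this proves \eqref{allscales}.
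\end{proof}

\end{document}
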